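\documentclass[a4paper,12pt,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\T{{\mathbb T}}
\def\Z{{\mathbb Z}}
\def\N{{\mathbb N}}
\def\e{\varepsilon}
\def\cH{{\mathcal H}}
\def\cU{{\mathcal U}}
\def\cW{{\mathcal W}}
\def\cK{{\mathcal K}}
\def\cD{{\mathcal D}}
\def\cN{{\mathcal N}}
\def\bj{{\mathbf j}}
\newcommand{\av}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\begin{document}
\title[Large KAM tori for the BO equation]{Large KAM tori for quasi-linear perturbations of the Benjamin-Ono equation on the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that most finite gap tori of the Benjamin-Ono equation, of any size and any dimension, persist under small analytic perturbations, Hamiltonian or reversible, which contain as many derivatives as the dispersive term. The proof rests on the analyticity of the Birkhoff map and on a nonlinear change of variables which turns the perturbation into a bounded analytic vector field.
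\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the equation
\begin{equation}\label{pde}
\partial_t u=X_\e(u):=\cH\partial_x^2u-\partial_x(u^2)+\e F(u)
\end{equation}
for a real valued function $u$ on $\T:=\R/2\pi\Z$. Here $\cH$ is the Hilbert transform, with symbol $-i\,\mathrm{sign}(n)$, and $F$ is a nonlinear perturbation. For $\e=0$, \eqref{pde} is the Benjamin-Ono equation. Its Birkhoff map $\Phi:u\mapsto(\zeta_n)_{n\ge1}$ (see Appendix \ref{birkhoff}) transforms the flow on functions of mean zero into
\begin{equation}\label{freq}
\dot\zeta_n=i\omega_n(I)\zeta_n,\qquad \omega_n(I)=n^2-2\sum_{j\ge1}\min(j,n)I_j,\qquad I_j=|\zeta_j|^2 .
\end{equation}
Fix a finite nonempty set $S\subset\N$, and let $\nu:=|S|$, $N:=\max S$. For $\xi\in\R^S_{>0}$ and $\varphi\in\T^S$, let $U^0_\xi(\varphi,\cdot)$ be the function with coordinates $\zeta_j=\sqrt{\xi_j}\,e^{i\varphi_j}$ for $j\in S$ and $\zeta_n=0$ otherwise. This parametrizes a finite gap torus with frequencies $\omega_j(\xi)$, $j\in S$. Our goal is to show that most of these tori survive when $F$ contains two derivatives.

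We first describe the perturbations. Let $\av f$ be the mean of $f$, let $\partial_x^{-1}f$ be the primitive of mean zero of $f-\av f$, and put $|D|:=\cH\partial_x$, $f^\vee(x):=f(-x)$. An {\em expression of order $r$} is a map obtained from $u,\partial_xu,\dots,\partial_x^ru$ by finitely many applications of $\cH$, $\partial_x^{-1}$, $\av{\cdot}$ and of substitutions
$$
(E_1,\dots,E_m)\mapsto f(\e,x,E_1,\dots,E_m),
$$
where $f$ is real analytic near $\{0\}\times\T\times\R^m$. We assume that $F$ is an expression of order $2$. At a smooth $u$ its differential has the form (Lemma \ref{symbol})
\begin{equation}\label{dF}
dF(u)=(a_0+a_1\cH)\partial_x^2+(b_0+b_1\cH)\partial_x+\text{an operator bounded on }L^2 .
\end{equation}
We call $F$ {\em dispersive} if, for all smooth real $u$ and small real $\e$,
\begin{equation}\label{D}
a_0=0,\qquad \Big\langle \frac{b_1}{1+\e a_1}\Big\rangle=0 .
\end{equation}
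This is a condition of Mizohata type, which excludes parabolic terms. We make one of the following two assumptions.
\begin{itemize}
\item[(H)] $F$ is Hamiltonian: $F=\partial_x\nabla\mathcal P$, where $\mathcal P$ is the mean of an expression of order $2$.
\item[(R)] $F$ is dispersive and reversible: $F(u^\vee)=-F(u)^\vee$.
\end{itemize}
Hamiltonian perturbations are automatically dispersive (Lemma \ref{symbol}). The main result is the following.

\begin{theorem}\label{main}
Assume (H) or (R), and let $\Xi\subset\R^S_{>0}$ be a compact set on which $\omega_N$ does not vanish. There are $\e_*,\gamma,\sigma,C>0$ such that for $0<|\e|<\e_*$ there is a closed set $\Xi_\e\subset\Xi$ with
$$
\mathrm{meas}(\Xi\setminus\Xi_\e)\le C|\e|^\gamma
$$
and with the following properties.\\
(i) For every $\xi\in\Xi_\e$ there are a Diophantine vector $\omega_\xi\in\R^S$ and a real analytic function $U_\xi:\T^S\times\T\to\R$ such that $u(t,x)=U_\xi(\varphi+t\omega_\xi,x)$ solves \eqref{pde} for every $\varphi\in\T^S$.\\
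(ii) The functions $U_\xi$ and $U_\xi^0$ are holomorphic for $|\Im\varphi|,|\Im x|<\sigma$, and $|U_\xi-U^0_\xi|\le C|\e|^\gamma$ there.\\
(iii) The supremum and the Lipschitz constant of $\xi\mapsto\omega_\xi-(\omega_j(\xi))_{j\in S}$ on $\Xi_\e$ are at most $C|\e|^\gamma$.
\end{theorem}

\begin{remark}
(i) There is no restriction on $S$ or on the size of $\xi$. The condition $\omega_N\ne0$ removes one hyperplane and is used only under (H). By item (ii), $U_\xi$ defines an embedded invariant torus in every Sobolev space.\\
(ii) Assumption (H) holds for
$$
\mathcal P=\Big\langle f_0(x,u,\cH u)+\sum_{l=1}^m f_l(x,u,\cH u)\,|D|\,h_l(x,u,\cH u)\Big\rangle
$$
with arbitrary real analytic $f_l,h_l$. An example is $F=\partial_x(u|D|u+\frac12|D|(u^2)+u^3)$.\\
(iii) Assumption (R) holds for $F=\partial_xf(x,u,|D|u)$ if $f$ is even in $x$; here $b_1=\partial_xa_1$. It also holds for every reversible, fully nonlinear $F=f(x,u,\cH u,u_x,\cH u_{xx})$; here $b_1=0$.
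\end{remark}

The theorem has two direct consequences. The second concerns a fixed equation, without a small parameter.

\begin{corollary}\label{cor}
(i) Assume (H) or (R). Let $s\ge0$, $\eta>0$, and let $u_0\in H^s$ be real with mean zero. For all sufficiently small $\e$, equation \eqref{pde} has an analytic quasi-periodic solution with $\|u(0)-u_0\|_s<\eta$.\\
(ii) Let $f$ be real analytic near $0\in\R^2$, with $f(u,p)=p-u^2+O(|u|^3+|up|+p^2)$, and let $\Xi$ be as in Theorem \ref{main}. For all small $\e>0$ and all $\xi\in\Xi$ outside a set of measure $O(\e^\gamma)$, the equation
$$
\partial_tu=\partial_xf(u,|D|u)
$$
has quasi-periodic solutions $\e U_\xi(\varphi+\e^2t\omega_\xi,\e x)$ of spatial period $2\pi/\e$, where $U_\xi=U^0_\xi+O(\e^\gamma)$.
\end{corollary}

\noindent{\em Ausgangslage.}
The Birkhoff map was constructed by G\'erard and Kappeler \cite{GK} and extended to all $H^s$, $s>-1/2$, in \cite{GKT1}. In \cite{GKT2}, G\'erard, Kappeler and Topalov studied the Lax operator for complex potentials and proved that the moment map is analytic. They named KAM theory for the Benjamin-Ono equation as the eventual purpose of that study, and used it in \cite{GKT3} to show that $\Phi$ is a real analytic diffeomorphism.

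For the KdV equation, large finite gap tori persist under perturbations with one derivative by the work of Kuksin \cite{Ku} and of Kappeler and P\"oschel \cite{KP}. Quasi-linear perturbations were treated by Baldi, Berti and Montalto \cite{BBM} near zero, and by Berti, Kappeler and Montalto \cite{BKM} at arbitrary amplitude.

The Benjamin-Ono equation has weaker dispersion, and a perturbation with one derivative already falls outside the scope of \cite{Ku,KP}. This limiting case was reached by Liu and Yuan \cite{LY}, with an application at small amplitude. Infinite-dimensional tori of generalized Benjamin-Ono equations are the subject of the recent preprint \cite{Hu}. For perturbations with two derivatives, Baldi \cite{Ba} constructed small time periodic solutions of reversible equations with a cubic leading nonlinearity. At large amplitude, Kappeler and Montalto \cite{KM} built normal form coordinates with pseudo-differential expansions, and Bambusi and G\'erard \cite{BG} proved a Nekhoroshev theorem for perturbations which lose no derivative. We know of no earlier KAM theorem for large tori of this equation under perturbations with two derivatives.

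\smallskip
\noindent{\em Ideas of the proofs.}
The papers \cite{Ba,BBM,BKM} use a Nash-Moser iteration. At each step they straighten the highest order coefficient of the {\em linearized} equation by a diffeomorphism of the circle. We do this once, for the {\em nonlinear} equation, with a diffeomorphism $\chi$ which depends on the solution. The new unknown is essentially $(\partial_x^ku)\circ\chi$ for a large $k$. This change of unknown involves composition, so it is not smooth on Sobolev spaces. Nevertheless the transformed vector field is analytic, because no rough function is composed with $\chi$ in it. Solution dependent parametrizations are familiar from interface problems \cite{HLS}.

Next, a gauge transform of the type used in \cite{HO,Ta} removes the terms of order one. We then apply the inverse of the gauge transform of the unperturbed equation. After a change of time, the result is the Benjamin-Ono equation itself plus a small {\em bounded} analytic vector field (Theorem \ref{semilinear}). At this point analyticity and symmetries are all that is needed from $\Phi$, besides its canonical properties.

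The new coordinates are not canonical, and they contain an additional angle, the position of the moving frame. We therefore prove a KAM theorem adapted to this setting (Theorem \ref{kam}). Its iteration is the classical one, as in \cite{KP}. In the Hamiltonian case the drift of the actions is controlled by the approximate isotropy of approximately invariant tori, an idea used for instance in \cite{BB}.

\smallskip
\noindent{\em Further questions.}
We do not address the linear stability of the tori, nor perturbations of finite smoothness. Densities which depend nonlinearly on $|D|^{1/2}u$ produce terms of order $3/2$ and are not covered.

\smallskip
\noindent{\em Organisation.}
Sections \ref{straight} and \ref{gauge} contain the reduction to a semilinear equation. Section \ref{divisors} treats the small divisors and Section \ref{iteration} the KAM theorem. Theorem \ref{main} and Corollary \ref{cor} are proved in Section \ref{final}. Appendix \ref{birkhoff} recalls what we use about $\Phi$, and Appendix \ref{hilbert} deals with the Hilbert transform in new variables.

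\smallskip
\noindent{\em Notation.}
$H^s$ is the Sobolev space of complex valued functions on $\T$, with norm $\|\cdot\|_s$, and $H^s_{r,0}$ is the set of its real elements of mean zero. Smooth means $C^\infty$. For integer vectors, $|\ell|$ is the $\ell^1$ norm. Throughout,
$$
k:=12 .
$$

\section{Straightening the principal part}\label{straight}

In this section and the next we assume (H) or (R). We fix a bounded subset $\cK$ of $H^{k+1}_{r,0}$ which is closed in $H^k$ and invariant under translations and under $v\mapsto v^\vee$. It is compact in $H^k$.

A map of $(\e,\beta,v)\in\C\times\C/2\pi\Z\times H^k$ with values in a Banach space is called {\em regular} if it is holomorphic and bounded on a set
$$
|\e|<\rho,\qquad |\Im\beta|<\rho,\qquad \mathrm{dist}_{H^k}(v,\cK)<\rho .
$$
The number $\rho>0$ will be decreased finitely many times. Put
$$
\tau_a(\beta,v):=(\beta+a,v(\cdot+a)),\qquad \iota(\beta,v):=(-\beta,v^\vee).
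$$
A regular map with values in a function space is {\em covariant} if it intertwines $\tau_a$ with translation by $a$. Differentiating in $a$ shows that a covariant map takes smooth values at smooth $v$. An identity between regular maps which holds for real arguments with $v$ smooth holds everywhere.

The goal of these two sections is the following result.

\begin{theorem}\label{semilinear}
There are regular maps of $(\e,\beta,w)$, real for real arguments,
$$
g,\,U\in H^{k-2},\qquad R\in H^k,\qquad c,\,R_0\in\C,
$$
with $g=0$, $U=w$, $c=1$ at $\e=0$, which have the following properties. For real arguments put $\chi(y):=y+\beta+\partial_y^{-1}g(y)$, $\cU:=U\circ\chi^{-1}$, and
$$
Y(\beta,w):=\big(2\av w+\e R_0,\ \ \cH w_{yy}-2(w-\av w)w_y+\e R\big).
$$
(i) If $w$ is smooth, then $c\,d\cU[Y]=X_\e(\cU)$.\\
(ii) The maps $g,U,R$ are covariant, and $c,R_0,\cU$ are invariant under $\tau_a$. Under (R), $Y$ anticommutes with $\iota$.\\
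(iii) One has $\av\cU=\av w$. The one-form $\alpha:=\frac12\av{\partial_x^{-1}\cU\,d\cU}$, and $\av{E(\cU)}$ for any expression $E$ of order $2$, extend to regular maps.
\end{theorem}

Here $d$ is the differential in $(\beta,w)$. Since $H^{k-2}\subset C^9$, the map $\cU$ is twice continuously differentiable with values in $C^3(\T)$.

We start with the structure of expressions. The $x$-derivative of an expression of order $r$ is an expression of order $r+1$. Its derivative in the direction $X_\e(u)$ is an expression of order $r+2$.

\begin{lemma}\label{symbol}
Let $E$ be an expression of order $2$. There are unique operators $e_j=e_j'+e_j''\cH$, $j=1,2$, whose coefficients are expressions of order $2$, such that $dE(u)-e_2\partial_x^2-e_1\partial_x$ is bounded on $L^2$ for smooth $u$. Moreover, (H) implies \eqref{D}.
\end{lemma}

\begin{proof}
Uniqueness follows by applying the operator to $e^{inx}$ and letting $n\to\pm\infty$. Commutators of $\cH$ with smooth functions are smoothing, so existence follows by induction from these rules.
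\begin{itemize}
\item For $u$, $u_x$, $u_{xx}$, the pair $(e_2,e_1)$ is $(0,0)$, $(0,1)$, $(1,0)$ respectively.
\item For $f(\e,x,E_1,\dots,E_m)$ it is $\sum_if_i\,(e_{2,i},e_{1,i})$, where $f_i=\partial f/\partial E_i$.
\item For $\cH E$, each $e'+e''\cH$ is replaced by $-e''+e'\cH$.
\item For $\partial_x^{-1}E$ the pair is $(0,e_2)$, and for $\av E$ it is $(0,0)$.
\end{itemize}
Under (H), the operator $\partial_x^{-1}dF(u)$ is symmetric on functions of mean zero. Up to a compact operator it equals
$$
(a_0+a_1\cH)\partial_x+(b_0-\partial_xa_0)+(b_1-\partial_xa_1)\cH .
$$
Comparing with the adjoint gives $a_0=0$ and $2(b_1-\partial_xa_1)=\partial_xa_1$. Hence $b_1=\frac32\partial_xa_1$, and \eqref{D} follows.
\end{proof}

Call an expression {\em even} or {\em odd} if $E(u^\vee)=E(u)^\vee$ or $E(u^\vee)=-E(u)^\vee$. Under (R), uniqueness in Lemma \ref{symbol} shows that $a_1,b_0$ are even and $b_1$ is odd.

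Put $A:=1+\e a_1$ and $c:=\av{A^{-1/2}}^{-2}$. Given a real pair $(\beta,u)$, define
\begin{equation}\label{chart}
\begin{gathered}
\psi:=x-\beta+\partial_x^{-1}(c/A)^{1/2},\qquad \chi:=\psi^{-1},\\
V:=(\partial_x^ku)\circ\chi,\qquad v:=\av u+\partial_y^{-k}V .
\end{gathered}
\end{equation}
Since $(c/A)^{1/2}$ has mean $1$, the map $\psi$ is a diffeomorphism of $\T$ and
\begin{equation}\label{eikonal}
A\psi_x^2=c .
\end{equation}
The substitution $y=\psi(x)$ also gives $\av{\chi-y}=\beta$. The next lemma inverts the map $(\beta,u)\mapsto(\beta,v)$.

\begin{lemma}\label{inverse}
There are covariant regular maps $g,U\in H^{k-2}$ of $(\e,\beta,v)$, with $g=0$ and $U=v$ at $\e=0$, such that the following holds.\\
(i) For real arguments, $\chi=y+\beta+\partial_y^{-1}g$ and $u=U\circ\chi^{-1}$ satisfy \eqref{chart}. If $v$ is smooth, so is $u$. In that case every real pair close to $(\beta,u)$ in $\T\times C^\infty$ is recovered in this way from its image under \eqref{chart}.\\
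(ii) For $j\le k$, $(\partial_x^ju)\circ\chi$ extends to a regular map with values in $L^2$. If $E$ is an expression of order $r$, $2\le r<k$, then $E(u)\circ\chi$ extends to a regular map with values in $H^{k-r}$.
\end{lemma}

\begin{proof}
First let $g$ be an independent small element of $H^{k-2}$ with mean zero, and put $\chi=y+\beta+\partial_y^{-1}g$. For real $\chi$, composition with $\chi$ transforms $\cH$ into the operator $\cH_\chi$ of Lemma \ref{kernel}. It transforms $\av\cdot$ and $\partial_x^{-1}$ into
$$
\av f_\chi:=\av{\chi'f},\qquad \mathcal I_\chi f:=\tilde f-\av{\tilde f}_\chi,\quad \tilde f:=\partial_y^{-1}\big(\chi'(f-\av f_\chi)\big).
$$
These formulas are holomorphic in $g$, and $\mathcal I_\chi$ maps $H^j$ to $H^{j+1}$ for $0\le j\le k-2$. Define
$$
U_k:=\partial_y^kv-\av{\partial_y^kv}_\chi,\quad U_j:=\mathcal I_\chi U_{j+1}\ \ (1\le j<k),\quad U_0:=\mathcal I_\chi U_1+\av v .
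$$
Then $U_j$ is holomorphic with values in $H^{k-\max(j,2)}$. For real data, $u:=U_0\circ\chi^{-1}$ satisfies $\av u=\av v$ and $(\partial_x^ju)\circ\chi=U_j$.

Let $E$ be an expression of order $r$, $2\le r<k$. In its definition replace $x$, $\partial_x^ju$, $\cH$, $\partial_x^{-1}$, $\av\cdot$ by $\chi$, $U_j$, $\cH_\chi$, $\mathcal I_\chi$, $\av\cdot_\chi$. Since $H^{k-r}$ is an algebra, we obtain a holomorphic map $E^\chi$ of $(\e,\beta,v,g)$ with values in $H^{k-r}$. It equals $E(u)\circ\chi$ for real data.

Now \eqref{eikonal} is equivalent to
$$
1+g=(A^\chi)^{1/2}/\av{(A^\chi)^{1/2}},
$$
an equation in $H^{k-2}$. At $\e=0$ its right side is $1$ for all $g$. By the implicit function theorem and the compactness of $\cK$, it has a unique small solution $g$, which is regular. Put $U:=U_0$. All the operations used commute with translations, so $g$ and $U$ are covariant. This gives (ii) and the first two claims of (i).

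Conversely, start from a nearby smooth pair and define $\chi,v$ by \eqref{chart}. Then $U_j=(\partial_x^ju)\circ\chi$ for all $j$, and $\chi'-1$ is a small solution of the last equation. Uniqueness gives the last claim of (i).
\end{proof}

Put $q:=\partial_x^ku$. A function of $(\e,u)$ is called {\em negligible} if its composition with $\chi$ extends to a regular map with values in $L^2$. We write $\equiv$ for equality up to negligible terms. By Lemmas \ref{inverse} and \ref{kernel}:
\begin{itemize}
\item $\partial_x^ju$, $j\le k$, and expressions of order $k-4$ are negligible.
\item Negligible terms remain so under $\cH$, $\partial_x^{-1}$, $\av\cdot$ and multiplication by expressions of order $k-4$.
\item If $e$ is an expression of order $k-4$, then $[\cH,e]q$ composed with $\chi$ equals $[\cH_\chi,e\circ\chi]V$, which is regular in $H^2$. So $\partial_x^j[\cH,e]q\equiv0$ for $j\le2$.
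\end{itemize}
The last point and the Leibniz rule give
\begin{equation}\label{comm}
[\cH,e]\partial_x^jq\equiv0\qquad(j\le2,\ e\text{ of order }3).
\end{equation}

\begin{lemma}\label{top}
Let $E,e_2,e_1$ be as in Lemma \ref{symbol}. Then $\partial_x^jE\equiv0$ for $j\le k-2$, and
$$
\partial_x^{k-1}E\equiv e_2q_x,\qquad \partial_x^kE\equiv e_2q_{xx}+(e_1+k\,\partial_xe_2)q_x ,
$$
where $\partial_xe_2$ is obtained by differentiating the coefficients of $e_2$.
\end{lemma}

\begin{proof}
We follow the rules in the proof of Lemma \ref{symbol}. The claim is clear for $u,u_x,u_{xx}$. It passes to $\partial_x^{-1}E$ and $\av E$ directly, and to $\cH E$ by \eqref{comm}.

Let $E=f(\e,x,E_1,\dots,E_m)$ and expand $\partial_x^jE$, $j\le k$, by the chain rule. In each product, all factors but one carry at most $k/2$ derivatives. These factors are expressions of order $k/2+2=k-4$. If the remaining factor carries at most $k-2$ derivatives, the product is negligible. Hence $\partial_x^jE\equiv0$ for $j\le k-2$, and
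$$
\partial_x^{k-1}E\equiv\sum_if_i\,\partial_x^{k-1}E_i,\qquad
\partial_x^kE\equiv\sum_i\big(f_i\,\partial_x^kE_i+k(\partial_xf_i)\,\partial_x^{k-1}E_i\big).
$$
Inserting the formulas for the $E_i$ gives the claim.
\end{proof}

Let $(\beta,u)$ be a real smooth pair given by Lemma \ref{inverse}. In the rest of this section and in Section \ref{gauge}, a dot denotes the derivative at $s=0$ along the curve
\begin{equation}\label{curve}
s\mapsto\big(\beta+s\mu,\ u+sX_\e(u)\big),
\end{equation}
where the number $\mu=\mu(u)$ will be chosen now. By \eqref{chart}, $\dot\psi=-\mu+\partial_x^{-1}\dot\psi_x$, and $\dot\psi_x$ is an expression of order $4$ which does not depend on $\mu$. Put
$$
p_1:=(\e b_0-2u)\psi_x-\dot\psi,\qquad p_2:=A\psi_{xx}+(\e b_1+kA_x)\psi_x .
$$
We choose $\mu$ so that $\av{p_1\psi_x}=0$. Then $\mu,p_1,p_2$ are expressions of order $4$, and $\mu=2\av u$ at $\e=0$. By \eqref{eikonal},
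$$
p_2\psi_x=c\Big(\frac{\psi_{xx}}{\psi_x}+\frac{\e b_1+kA_x}{A}\Big).
$$
Together with \eqref{D} this gives
\begin{equation}\label{means}
\av{p_1\psi_x}=\av{p_2\psi_x}=0 .
\end{equation}
Under (R), $\mu$ and $p_1$ are even, and $p_2$ is odd.

\begin{lemma}\label{Veq}
Up to a regular map with values in $L^2$,
$$
\dot V=c\,\cH V_{yy}+(p_1\circ\chi)V_y+(p_2\circ\chi)\cH V_y .
$$
\end{lemma}

\begin{proof}
Lemma \ref{top}, applied to $X_\e$, gives
$$
\dot q\equiv A\cH q_{xx}+(\e b_1+kA_x)\cH q_x+(\e b_0-2u)q_x .
$$
From $q=V\circ\psi$ we get $\dot V=\dot q\circ\chi-(\dot\psi\circ\chi)V_y$. In the variable $y$, the operators $\partial_x$ and $\partial_x^2$ become $\psi_x\partial_y$ and $\psi_x^2\partial_y^2+\psi_{xx}\partial_y$. Moreover $(\cH q)\circ\chi=\cH_\chi V$, which differs from $\cH V$ by a regular map with values in $H^2$. The claim follows from \eqref{eikonal}.
\end{proof}

\section{Proof of Theorem \ref{semilinear}}\label{gauge}

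It remains to remove the terms of order one in Lemma \ref{Veq}. Define
$$
\Theta^\pm:=\Big(\partial_x^{-1}\frac{(p_2\pm ip_1)\psi_x}{2c}\Big)\circ\chi .
$$
By Lemma \ref{inverse}, $\Theta^\pm$ is regular with values in $H^{k-4}$. For any expression $E$, the derivative of $E\circ\chi$ along \eqref{curve} is $(\dot E-\dot\psi E_x/\psi_x)\circ\chi$. Hence $\dot\Theta^\pm$ is regular with values in $H^{k-6}$. By \eqref{means},
\begin{equation}\label{Theta}
2c\,\Theta^\pm_y=(p_2\pm ip_1)\circ\chi .
\end{equation}

Let $M\ge1$. Denote by $\Pi^\pm$ the projections onto the frequencies $\pm n>M$, and by $\Pi^0$ the projection onto $|n|\le M$. We define the covariant regular map
$$
\cW_\e(\beta,v):=\av v+\partial_y^{-k}\big(\Pi^0V+\Pi^+(e^{\Theta^+}V)+\Pi^-(e^{\Theta^-}V)\big)\in H^k .
$$
It is real for real arguments. Under (R) it commutes with the reflection, which exchanges $\Theta^+$ and $\Theta^-$. At $\e=0$ one has $V=\partial_y^kv$ and $\Theta^\pm=\mp i\partial_y^{-1}v$. Thus $\cW_0$ depends only on $v$.

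\begin{lemma}\label{Weq}
There is a regular map $B_\e(\beta,v)\in H^k$ such that, along \eqref{curve},
$$
\dot\cW_\e=c\,(\cH\partial_y^2\cW_\e+B_\e).
$$
\end{lemma}

\begin{proof}
The derivatives of $\av v=\av u$ and of $\Pi^0V$ are regular, since $\dot V$ is regular with values in $H^{-2}$. For the other two terms we compute up to regular maps with values in $L^2$, and omit the composition with $\chi$. By Lemma \ref{kernel}, $[\cH,e]\partial_y^j$ is bounded on $L^2$ for $e\in H^4$ and $j\le2$. Also $\Pi^\pm\cH=\mp i\Pi^\pm$. By Lemma \ref{Veq}, the derivative of $\Pi^\pm(e^{\Theta^\pm}V)$ therefore equals
$$
\Pi^\pm e^{\Theta^\pm}\big(\mp ic\,V_{yy}+(p_1\mp ip_2)V_y\big).
$$
On the other hand, $c\cH\partial_y^2\Pi^\pm(e^{\Theta^\pm}V)$ equals
$$
\Pi^\pm e^{\Theta^\pm}\big(\mp ic\,V_{yy}\mp2ic\,\Theta^\pm_yV_y\big).
$$
The two expressions agree by \eqref{Theta}.
\end{proof}

\begin{lemma}\label{invertible}
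If $M$ is large enough, $d\cW_0(v)$ is invertible on $H^k$ for all $v\in\cK$.
\end{lemma}

\begin{proof}
The map $\cW_0$ preserves the mean. For $h\in H^k$ put $f=\partial_y^kh$. Then
$$
\partial_y^k\,d\cW_0(v)h=\Pi^0f+\sum_\pm\Pi^\pm(e^{\Theta^\pm}f)+\sum_\pm\Pi^\pm\big(\mp i\,e^{\Theta^\pm}\,\partial_y^{-1}h\ \partial_y^kv\big).
$$
Since $\cK$ is bounded in $H^{k+1}$, the last sum is $O(M^{-1}\|h\|_k)$ in $L^2$. The operators $\Pi^\pm e^{\Theta^\pm}\Pi^\mp$ also have norm $O(M^{-1})$. What remains is a uniformly bounded block triangular operator. Its diagonal blocks are the identity and the Toeplitz operators $\Pi^\pm e^{\Theta^\pm}\Pi^\pm$.

Split $\Theta^+=\Theta_>+\Theta_<$ into positive and negative frequencies. Then
$$
\Pi^+e^{\Theta^+}\Pi^+=(\Pi^+e^{\Theta_<}\Pi^+)(\Pi^+e^{\Theta_>}\Pi^+),
$$
and each factor is inverted by changing the sign of its exponent. The same applies to $\Pi^-$. The inverses are bounded uniformly in $M$ and $v\in\cK$, which proves the lemma.
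\end{proof}

\noindent{\em Proof of Theorem \ref{semilinear}.}
Fix $M$ as in Lemma \ref{invertible}. By the implicit function theorem and compactness, the equation
\begin{equation}\label{match}
\cW_\e(\beta,v)=\cW_0(w)
\end{equation}
has a unique solution $v$ near $w$. It is a regular map of $(\e,\beta,w)$, with $v=w+O(\e)$ and $\av v=\av w$. By uniqueness it is covariant, and under (R) it commutes with the reflection. Since $d_wv=\mathrm{Id}+O(\e)$, the map $w\mapsto v$ is locally invertible. From now on we regard $g,U,c,\mu$ as functions of $(\e,\beta,w)$. Define $R_0$ and $R$ by
$$
\mu/c=2\av w+\e R_0,\qquad \e R=d\cW_0(w)^{-1}\big(B_\e(\beta,v)-B_0(\beta,w)\big).
$$
Both are regular.

Let $(\beta,w)$ be real with $w$ smooth. Then $v$ and $u=\cU(\beta,w)$ are smooth. By Lemma \ref{inverse}(i), the curve \eqref{curve} corresponds to a $C^1$ curve $(\beta_s,w_s)$ in $\T\times H^k$, and $\cU(\beta_s,w_s)=u+sX_\e(u)$. Differentiating \eqref{match} and using Lemma \ref{Weq}, we get
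$$
d\cW_0(w)\dot w=c\big(\cH\partial_y^2\cW_0(w)+B_\e(\beta,v)\big).
$$
For $\e=0$ we have $v=w=u(\cdot+\beta)$ and $\mu=2\av u$. So in that case the same identity reads
$$
d\cW_0(w)\big(\cH w_{yy}-2(w-\av w)w_y\big)=\cH\partial_y^2\cW_0(w)+B_0(\beta,w).
$$
Comparing the two identities gives $(\dot\beta,\dot w)=c\,Y(\beta,w)$. This proves (i).

The vector field $(\mu(u),X_\e(u))$ and the factor $c(u)$ do not depend on $\beta$. In the variables $(\beta,w)$, the shift of $\beta$ at fixed $u$ is $\tau_a$. Under (R), this vector field anticommutes with $(\beta,u)\mapsto(-\beta,u^\vee)$, which leaves $c$ invariant and becomes $\iota$. This proves (ii).

Item (iii) follows from Lemma \ref{inverse}(ii) and the formula
$$
\alpha=\tfrac12\big\langle \mathcal I_\chi U\ \big(dU-(U_y/\chi')\,d\chi\big)\big\rangle_\chi .
$$
\hfill$\square$

\section{Small divisors}\label{divisors}

Let $\mathbb A:=\Z\setminus(S\cup-S)$. Note that $0\in\mathbb A$. We use vectors with indices in $\{0\}\cup S$, and put
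$$
\bj:=(1,(j)_{j\in S}),\qquad \omega^0:=(0,(\omega_j(\xi))_{j\in S}).
$$
For $n\in\mathbb A$ put $\Omega^0_n:=\mathrm{sign}(n)\,\omega_{|n|}(\xi)$, with $\Omega^0_0:=0$. Given frequencies $\omega$ and $(\Omega_n)_{n\in\mathbb A}$, the {\em divisors of order $K$} are the numbers
\begin{equation}\label{div}
d=\ell\cdot\omega-\Omega_n+\Omega_{n'},\qquad 0<|\ell|\le K,\quad n,n'\in\mathbb A,\quad \ell\cdot\bj=n-n',
\end{equation}
where $\ell=(\ell_0,\ell')\in\Z\times\Z^S$.

\begin{lemma}\label{measure}
There are $\lambda,C>0$, depending only on $S$ and $\Xi$, with the following property. Let $\omega$, $\Omega_n$ be complex valued functions on a closed set $\Xi'\subset\Xi$, with $\Omega_0=0$. Assume that $\omega-\omega^0$ and all $\Omega_n-\Omega_n^0$ have supremum and Lipschitz constant at most $\lambda$. Then for $K\ge2$, the set of $\xi\in\Xi'$ at which some divisor of order $K$ satisfies $|d|<K^{-\nu-3}$ has measure at most $C/K$.
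\end{lemma}

\begin{proof}
We first consider the unperturbed divisors $d^0$. The map $\xi\mapsto\omega^S:=(\omega_j(\xi))_{j\in S}$ is an affine isomorphism, because the matrix $(\min(i,j))_{i,j\in S}$ is positive definite. The function $n\mapsto\omega_n(\xi)-n^2$ vanishes at $0$, is affine between consecutive elements of $S\cup\{0\}$, and is constant for $n\ge N$. Hence
$$
\Omega_n^0=l_n\cdot\omega^S+t_n,\qquad t_n\in\Z,
$$
where $l_n$ and $t_n$ are odd in $n$ and are given as follows. Let $\mathbf e_j$ be the standard basis of $\R^S$, and $\mathbf e_0:=0$. If $n>N$, then $l_n=\mathbf e_N$ and $t_n=n^2-N^2>0$. If $a<n<b$ with $a,b$ consecutive in $S\cup\{0\}$, then
$$
l_n=\frac{b-n}{b-a}\,\mathbf e_a+\frac{n-a}{b-a}\,\mathbf e_b\notin\Z^S,\qquad t_n=-(n-a)(b-n)<0 .
$$

We claim that
\begin{equation}\label{nonres}
l_n-l_{n'}\in\Z^S\ \text{ and }\ t_n=t_{n'}\quad\Longrightarrow\quad n=n' .
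\end{equation}
Suppose that $n\ne n'$ and $t_n=t_{n'}$. Then $n$ and $n'$ are both nonzero. If their signs differ, exactly one of $|n|,|n'|$ exceeds $N$, so $l_n-l_{n'}\notin\Z^S$. Otherwise we may assume $0<n'<n$, and necessarily $n<N$. With $a<n<b$ as above, the $b$-component of $l_n-l_{n'}$ is $(n-\max(a,n'))/(b-a)$, which lies in $(0,1)$. This proves \eqref{nonres}.

Now consider a divisor \eqref{div}. If $n=n'$, we may take $n=n'=0$. Put $L:=1+|\ell'|+|n|+|n'|$. The last condition in \eqref{div} gives $|\ell|\le CL$. So $d-d^0$ has supremum and Lipschitz constant at most $C\lambda L$. For $n\ne n'$ one has $\big|n|n|-n'|n'|\big|\ge\max(|n|,|n'|)$, and therefore
$$
|d^0|\ge\tfrac12(|n|+|n'|)-C(1+|\ell'|).
$$
For small $\lambda$, it follows that $|d|<1$ is possible only if $L\le C(1+|\ell'|)$. This leaves $O(K^{\nu+2})$ divisors. Each has the form
$$
d^0=(\ell'-l_n+l_{n'})\cdot\omega^S-t_n+t_{n'} ,
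$$
and the vectors $l_n$ range over a finite set.

If $\ell'-l_n+l_{n'}=0$, then $L\le C$. Moreover $n\neq n'$, since otherwise $\ell'=0$ and then $\ell_0=0$. By \eqref{nonres}, $d^0$ is a nonzero integer, so $|d|\ge1/2$.

If $\ell'-l_n+l_{n'}\ne0$, then $|\nabla_\xi d^0|\ge(1+|\ell'|)/C\ge L/C$. For small $\lambda$, the difference quotients of $\Re d$ in the direction $\nabla_\xi d^0$ are at least $1/C$. By Fubini's theorem, $|d|<K^{-\nu-3}$ on a set of measure $O(K^{-\nu-3})$. Summing over the divisors proves the lemma.
\end{proof}

\section{A KAM theorem in noncanonical coordinates}\label{iteration}

Let $S'\subset\{0\}\cup S$. Let $\mathcal Z$ be the Hilbert sum of the spaces $\mathcal Z_0:=\C^{S'}$ and $\mathcal Z_n:=\C$, $n\in\mathbb A\setminus\{0\}$. We write its elements as $Z=(J,z)$ with $J\in\mathcal Z_0$, and we use angles $\theta=(\theta_0,(\theta_j)_{j\in S})$.

A point $(\theta,J,z)$ is {\em real} if $\theta,J$ are real and $z_{-n}=\overline{z_n}$. It is {\em smooth} if $z_n$ decays faster than any power of $|n|$. The symmetries are
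$$
\tau_a(\theta,J,z):=(\theta+a\bj,J,(e^{ina}z_n)),\qquad \iota(\theta,J,z):=(-\theta,J,(z_{-n})).
$$
To frequencies $\omega,\Omega_n$ with $\Omega_0=0$ we associate the vector field $\cN=(\omega,i\Omega Z)$. Here $\Omega$ is the closed operator which equals $\Omega_n$ on $\mathcal Z_n$. We write $\cN_0$ for the field with the frequencies $\omega^0,\Omega^0_n$.

Let $\cD(\sigma,r):=\{|\Im\theta|<\sigma,\ \|Z\|<r\}$, and let $\Xi^h$ be the complex $h$-neighborhood of $\Xi$. A vector field $P=(P^\theta,P^Z)$ is {\em admissible} if it is holomorphic in $(\theta,Z,\xi)$, is real at real points for real $\xi$, and commutes with all $\tau_a$. Its norm on $\cD(\sigma,r)$ is
$$
|P|:=\sup\big(|P^\theta|+r^{-1}\|P^Z\|\big),
$$
where the supremum also runs over the parameters. For $X=\cN_0+P$ on $\cD(\sigma_0,r_0)\times\Xi^h$ with $|P|\le\delta_0$, we consider two assumptions.
\begin{itemize}
\item[(R$'$)] $X$ anticommutes with $\iota$.
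\item[(H$'$)] There is a $\tau_a$-invariant one-form $\alpha$, holomorphic in $(\theta,Z,\xi)$, such that $\varpi:=d\alpha$ satisfies
$$
\|\varpi\|\le C_0,\qquad |\varpi(\partial_{\theta_j},\partial_{J_i})-\delta_{ij}|\le C_0\delta_0\quad(i,j\in S'),
$$
and $\varpi(X,\cdot)=0$ at real smooth points for real $\xi$.
\end{itemize}

\begin{theorem}\label{kam}
Given $\sigma_0,h,C_0>0$, there are $\delta_*,\kappa,C>0$ with the following property. Let $\delta_0\le\delta_*$ and $\delta_0^2\le r_0\le1$. Let $P$ be admissible with $|P|\le\delta_0$, and assume (R$'$) or (H$'$). Then there is a closed set $\Xi_*\subset\Xi$ with $\mathrm{meas}(\Xi\setminus\Xi_*)\le C\delta_0^\kappa$ such that for each $\xi\in\Xi_*$ there are a real vector $\omega^*$ and a holomorphic map $\Gamma$ on $\{|\Im\theta|<\sigma_0/2\}$, real for real $\theta$, with
$$
\omega^*\cdot\partial_\theta\Gamma=X(\Gamma),\qquad \Gamma(\theta+a\bj)=\tau_a\Gamma(\theta).
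$$
The maps $\omega^*-\omega^0$ and $\Gamma(\theta)-(\theta,0)$ have supremum and Lipschitz constant in $\xi$ at most $\delta_0^{1/2}$. Moreover,
\begin{equation}\label{dioph}
|\ell\cdot\omega^*|\ge\tfrac12\delta_0^{1/4}|\ell|^{-2\nu-6}\qquad(\ell\ne0,\ \ell\cdot\bj=0).
\end{equation}
\end{theorem}

\begin{proof}
For $m\ge0$ put
$$
\delta_{m+1}=\delta_m^{5/4},\quad r_{m+1}=\delta_m^{1/2}r_m,\quad \sigma_m=\tfrac12\sigma_0(1+2^{-m}),\quad K_m=\delta_m^{-\kappa},
$$
and $h_0=h$, $h_{m+1}=K_m^{-\nu-5}$. Then $r_m=r_0(\delta_m/\delta_0)^2\ge\delta_m^2$.

At step $m$, the letter $\Lambda$ denotes various quantities of the form $CK_m^p$, where $p$ depends only on $\nu$. Only finitely many of them occur. We choose first $\kappa$ and then $\delta_*$ so small that, for all $m$,
$$
\Lambda\le\delta_m^{-1/8},\qquad s_m:=\sigma_m-\sigma_{m+1}\ge K_m^{-1/2},\qquad \sum_{|\ell|>K_m}e^{-|\ell|s_m/4}\le\delta_m^4 .
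$$

We construct closed sets $\Xi=\Xi_0\supset\Xi_1\supset\cdots$, with complex $h_m$-neighborhoods $\mathcal O_m$, and maps $\Psi_m=\phi_0\circ\dots\circ\phi_{m-1}$ such that
$$
\Psi_m^*X=\cN_m+P_m,\qquad |P_m|\le\delta_m\quad\text{on }\cD(\sigma_m,r_m)\times\mathcal O_m ,
$$
with $P_m$ admissible. The frequencies $\omega^m,\Omega^m_n$ of $\cN_m$ will differ from those of $\cN_{m-1}$ by holomorphic functions on $\mathcal O_{m-1}$, bounded by $\delta_{m-1}$. Assume that this has been achieved up to $m$. We drop the index $m$ and write $+$ for $m+1$.

\smallskip
\noindent{\em Parameters.}
By Cauchy's estimate, the correction of the frequencies made at step $l<m$ has Lipschitz constant at most $C\delta_l/h_l\le\delta_l^{3/4}$ on the $h_l/2$-neighborhood of $\Xi_l$. So Lemma \ref{measure} applies on $\Xi_m$. Let $\Xi_+$ be the set of $\xi\in\Xi_m$ at which all divisors of order $K$ satisfy $|d|\ge K^{-\nu-3}$. Then $\mathrm{meas}(\Xi_m\setminus\Xi_+)\le C/K$. The divisors have Lipschitz constant at most $CK$, so $|d|\ge\frac12K^{-\nu-3}$ on $\mathcal O_+$.

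\smallskip
\noindent{\em The transformation.}
Let $Q:=(f_0(\theta),f_1(\theta)+f_2(\theta)Z)$, where
$$
f_0=P^\theta(\theta,0),\qquad f_1=P^Z(\theta,0),\qquad f_2=\partial_ZP^Z(\theta,0).
$$
Then $|f_0|$, $\|f_1\|/r$ and $\|f_2\|$ are at most $\delta$. Since $P$ commutes with $\tau_a$, the Fourier coefficients have the following structure:
\begin{itemize}
\item $\hat f_0(\ell)=0$ unless $\ell\cdot\bj=0$;
\item $\hat f_1(\ell)\in\mathcal Z_{\ell\cdot\bj}$;
\item $\hat f_2(\ell)$ maps $\mathcal Z_{n'}$ into $\mathcal Z_{n'+\ell\cdot\bj}$.
\end{itemize}
Here $\mathcal Z_n:=0$ for $n\notin\mathbb A$. Let $T$ be the truncation to the modes $0<|\ell|\le K$. We solve
$$
\begin{gathered}
\omega\cdot\partial F_0=Tf_0,\qquad \omega\cdot\partial F_1-i\Omega F_1=Tf_1,\\
\omega\cdot\partial F_2-i[\Omega,F_2]=Tf_2
\end{gathered}
$$
by dividing each Fourier block by $i$ times a divisor \eqref{div}. The norm of $\hat F_2(\ell)$ is the supremum of the norms of its blocks. Hence $F_0$, $F_1/r$, $F_2$ and their $\theta$-derivatives are bounded by $\Lambda\delta$ for $|\Im\theta|<\sigma$. The equations show that $\Omega F_1$ and $[\Omega,F_2]$ are bounded. So
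$$
\phi:=\mathrm{id}+\mathsf F,\qquad \mathsf F(\theta,Z):=(F_0,\ F_1+F_2Z),
$$
preserves the domain of $\Omega$. It maps $\cD(\sigma_+,r_+)$ into $\cD(\sigma-s/2,2r_+)$, and $\|d\phi-\mathrm{Id}\|\le\Lambda\delta$. The map $\phi$ is real and commutes with $\tau_a$. Under (R$'$) it also commutes with $\iota$.

Let $\bar Q$ be the average of $Q$ over $\theta$, and define $P'$ by $\phi^*(\cN+P)=\cN+\bar Q+P'$. The equations above say that $d\phi\,\cN-\cN\circ\phi=TQ$. Therefore
$$
d\phi\,P'=(P\circ\phi-P)+(P-Q)+(Q-TQ-\bar Q)-d\mathsf F\,\bar Q .
$$
We estimate the four terms in the norm of $\cD(\sigma_+,r_+)$, in which the $Z$-component is divided by $r_+=\delta^{1/2}r$. By Cauchy's estimate, the first and the last are at most $\Lambda\delta^2\delta^{-1/2}$. By Taylor's formula, the second is at most $C\delta\,\delta^{1/2}$. The third is a Fourier tail and is at most $\delta^2$. In the same weighted norm, $d\mathsf F$ is bounded by $\Lambda\delta^{1/2}$. Thus
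\begin{equation}\label{Pprime}
|P'|\le\Lambda\delta^{3/2}.
\end{equation}

The operator $\hat f_2(0)$ is block diagonal and $\hat f_1(0)\in\mathcal Z_0$. So we can write
$$
\cN+\bar Q=\cN_++\Delta ,
$$
where $\cN_+$ absorbs $\hat f_0(0)$ and the blocks of $\hat f_2(0)$ with $n\ne0$. The {\em drift} $\Delta$ has only a $J$-component, namely $\hat f_1(0)+\hat f_2(0)J$. The new frequencies $\Omega_n$ may be complex, which Lemma \ref{measure} allows. We put $P_+:=P'+\Delta$. The step is complete once we show that
\begin{equation}\label{drift}
|\Delta|\le\Lambda\delta^{3/2},
\end{equation}
since then $|P_+|\le\delta^{11/8}\le\delta_+$.

\smallskip
\noindent{\em The drift.}
Under (R$'$), the $J$-component of $P(\theta,J,0)$ is odd in $\theta$. Hence $\Delta=0$.

Assume (H$'$), and denote the pull-back of $\varpi$ by $\Psi_+$ again by $\varpi$. Since $\|d\Psi_+-\mathrm{Id}\|\le\delta_0^{1/2}$, this form is bounded uniformly in $m$, and the matrix $(\varpi(\partial_{\theta_j},\partial_{J_i}))_{i,j\in S'}$ is close to the identity.

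From now on we restrict to $z=0$, $|J|<r_+$. The map $\Psi_+(\theta,J,0)$ is holomorphic in a strip and commutes with $\tau_a$. So its $z$-component decays exponentially in $n$, and real points are mapped to real smooth points. The identity $\varpi(\cN_++\Delta+P',\cdot)=0$ therefore holds at real points, and by analyticity at all points. With $\varpi_{ij}:=\varpi(\partial_{\theta_i},\partial_{\theta_j})$ it gives
\begin{equation}\label{iso}
\sum_i\omega^+_i\varpi_{ij}=\eta_j:=-\varpi(\Delta+P',\partial_{\theta_j}).
\end{equation}
Since $\varpi$ is closed, it follows that
$$
\omega^+\cdot\partial_\theta\,\varpi_{ij}=\partial_{\theta_i}\eta_j-\partial_{\theta_j}\eta_i .
$$
Since $\varpi$ is exact and $\tau_a$-invariant, $\varpi_{ij}$ contains only Fourier modes with $\ell\ne0$ and $\ell\cdot\bj=0$. For those with $|\ell|\le K$ we have $|\ell\cdot\omega^+|\ge\frac14K^{-\nu-3}$.

Suppose that all $|\varpi_{ij}|\le W$ on some strip. The $J$-component of $\Delta$ is at most $2\delta r$. By \eqref{Pprime}, $|\eta_j|\le\Lambda(\delta r+\delta^{3/2}W)$ on that strip. Solving the last equation for the modes $|\ell|\le K$ and estimating the tail, we get
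$$
|\varpi_{ij}|\le\Lambda(\delta r+\delta^{3/2}W+\delta^4)
$$
on a strip narrower by $s/4$. We apply this twice, starting from $W=C$. As $r\ge\delta^2$, we obtain for real $\theta$
$$
|\varpi_{ij}|\le\Lambda(\delta r+\delta^3)\le r_+ .
$$
Together with \eqref{Pprime}, this gives $|\varpi(P',\partial_{\theta_j})|\le\Lambda\delta^{3/2}r_+$. Now average \eqref{iso} over real $\theta$. The left side has average zero. Hence the average of $\varpi(\Delta,\partial_{\theta_j})$ is at most $\Lambda\delta^{3/2}r_+$. The field $\Delta$ depends only on $J$, and the matrix $\varpi(\partial_{\theta_j},\partial_{J_i})$ is close to the identity. This proves \eqref{drift}.

\smallskip
\noindent{\em The limit.}
Put $\Xi_*:=\bigcap_m\Xi_m$. Its complement in $\Xi$ has measure at most $\sum_mC/K_m\le C\delta_0^\kappa$. Let $\Gamma_m(\theta):=\Psi_m(\theta,0)$. The difference $\Gamma_{m+1}-\Gamma_m$ is holomorphic on $\mathcal O_{m+1}$ and bounded by $\Lambda\delta_m$. So its Lipschitz constant on $\Xi_*$ is at most $\Lambda\delta_m/h_{m+1}\le\delta_m^{3/4}$. Thus $\Gamma_m\to\Gamma$ and $\omega^m\to\omega^*$ with the stated bounds. We have
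$$
X(\Gamma_m)=\omega^m\cdot\partial_\theta\Gamma_m+d\Psi_m\,P_m(\cdot,0),
$$
and the last term tends to $0$. Since $\Omega^0$ is closed, we can pass to the limit and obtain $X(\Gamma)=\omega^*\cdot\partial_\theta\Gamma$.

Finally, let $\ell\ne0$ with $\ell\cdot\bj=0$, and let $m$ be minimal with $|\ell|\le K_m$. Then $|\ell\cdot\omega^*|\ge\frac12K_m^{-\nu-3}$. If $m=0$, we have $K_0^{\nu+3}\le\delta_0^{-1/4}$. If $m>0$, we have $K_m<|\ell|^{5/4}$. This gives \eqref{dioph}.
\end{proof}

\section{Proof of Theorem \ref{main} and Corollary \ref{cor}}\label{final}

Let $\cK$ be the union of the finite gap tori with $\xi\in\Xi$. By Appendix \ref{birkhoff}, it has the properties required in Section \ref{straight}. Let $Y$ be the vector field of Theorem \ref{semilinear}.

\smallskip
\noindent{\em Coordinates.}
Put $\zeta=\Phi(w-\av w)$ and $\zeta_{-n}=\overline{\zeta_n}$. Define
$$
\begin{gathered}
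\theta_0=\beta,\qquad J_0=\av w,\qquad \zeta_{\pm j}=\sqrt{\xi_j+J_j}\,e^{\pm i\theta_j}\quad(j\in S),\\
z_n=|n|^{k+1/2}\zeta_n\quad(n\in\mathbb A\setminus\{0\}).
\end{gathered}
$$
The maps $\Phi^{\pm1}$ are real analytic and $\cK$ is compact. Hence these coordinates extend holomorphically to $\cD(\sigma_0,r_*)\times\Xi^h$, for some $\sigma_0,r_*,h>0$ independent of $\e$. By Appendix \ref{birkhoff}, they transform $\tau_a$ and $\iota$ into the symmetries of Section \ref{iteration}, and smooth points correspond to smooth $w$.

By \eqref{freq}, at smooth points $Y$ becomes
$$
\dot\theta_0=2J_0,\qquad \dot\theta_j=\omega_j(I),\qquad \dot J=0,\qquad \dot z_n=i\,\mathrm{sign}(n)\,\omega_{|n|}(I)z_n,
$$
plus $\e$ times a bounded admissible field. Here $I_n=\zeta_n\zeta_{-n}$. Uniformly in $n$,
$$
|\omega_n(I)-\omega_n(\xi)|\le2\sum_{j\in S}j|J_j|+2\sum_{j\notin S}j|I_j|\le C\|Z\| .
$$
So on $\cD(\sigma_0,r_0)$ with $r_0:=|\e|^{1/2}$ we have $Y=\cN_0+P$, where
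\begin{equation}\label{small}
|P|\le C(r_0+|\e|/r_0)\le\delta_0:=C|\e|^{1/2}.
\end{equation}
Under (R), we apply Theorem \ref{kam} with $S'=\{0\}\cup S$ and (R$'$).

\smallskip
\noindent{\em The Hamiltonian case.}
Under (H), consider the energy
$$
\mathcal E(u):=\av{\tfrac12u|D|u-\tfrac13u^3}+\e\mathcal P(u).
$$
By Theorem \ref{semilinear}(iii), $\mathcal E(\cU)$ is regular. At $\e=0$ and $Z=0$ it has a value $\mathcal E_0(\xi)$ which is independent of $\theta$, and its derivative in $J_N$ is $\omega_N(\xi)\ne0$. Decrease $\sigma_0,r_*,h$ if necessary. By the implicit function theorem, the set
$$
J_0=0,\qquad \mathcal E(\cU)=\mathcal E_0(\xi)
$$
is then the graph of a holomorphic, $\tau_a$-invariant function $J_N=O(|\e|+\|Z\|)$ of the remaining variables.

By Theorem \ref{semilinear}(i), $Y$ is tangent to this set at real smooth points, since $X_\e=\partial_x\nabla\mathcal E$ conserves the mean and the energy. Substituting the graph into the other components of $Y$, we obtain a field $X=\cN_0+P$ with $S'=S\setminus\{N\}$. It still satisfies \eqref{small}.

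We check (H$'$) for the restriction of the form $\alpha$ of Theorem \ref{semilinear}. This form is $\tau_a$-invariant and regular, so $\varpi=d\alpha$ and its derivatives are bounded. It is given by
$$
\varpi(\hat Z,\check Z)=\big\langle\partial_x^{-1}(d\cU\hat Z)\ d\cU\check Z\big\rangle .
$$
At a real smooth point and for $\check Z$ tangent to the level set, $d\cU\check Z$ has mean zero. Therefore
$$
c\,\varpi(X,\check Z)=\av{\nabla\mathcal E(\cU)\,d\cU\check Z}=d(\mathcal E\circ\cU)\check Z=0 .
$$
At $\e=0$ and $z=0$ we have $\cU=w(\cdot-\beta)$. Since $\Phi$ is canonical, there $\varpi=\sum_{j\in S}d(\theta_j-j\theta_0)\wedge dJ_j$. Hence $\varpi(\partial_{\theta_j},\partial_{J_i})=\delta_{ij}+O(r_0)$ for $i,j\in S'$. Thus (H$'$) holds and Theorem \ref{kam} applies.

\smallskip
\noindent{\em Return to the equation.}
In both cases we put $\Xi_\e:=\Xi_*$. For $\xi\in\Xi_\e$ we obtain a real analytic map $\Gamma(\theta)=(\beta,w)$ with values in $\T\times H^k$, such that
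$$
\omega^*\cdot\partial_\theta\Gamma=Y(\Gamma),\qquad \Gamma(\theta+a\bj)=\tau_a\Gamma(\theta).
$$
The second identity shows that $w$ is smooth. By Theorem \ref{semilinear}(i), $u(t)=\cU(\Gamma(\theta(t)))$ solves \eqref{pde} whenever
$$
\dot\theta=c(\Gamma(\theta))\,\omega^* .
$$

The maps $\cU\circ\Gamma$ and $c\circ\Gamma$ are invariant under $\theta\mapsto\theta+a\bj$. So they are functions of $\varphi':=(\theta_j-j\theta_0)_{j\in S}$, which we denote by $\tilde U(\varphi',\cdot)$ and $\tilde c(\varphi')$. By covariance,
$$
U(\Gamma(\theta))(y)=U(\Gamma(\theta+y\bj))(0),
$$
and likewise for $g$. Hence $U$ and $\chi-y-\theta_0$ are holomorphic in $(\theta,y)$ in a complex strip which does not depend on $\e$. There they differ by $O(|\e|^{1/4})$ from their unperturbed values. Take $\theta=(0,\varphi')$ and invert $\chi$ on a smaller strip. It follows that $\tilde U$ is holomorphic in $(\varphi',x)$ and that $\tilde U=U^0_\xi+O(|\e|^{1/4})$.

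It remains to remove the factor $\tilde c=1+O(\e)$ from the equation
$$
\dot\varphi'=\tilde c(\varphi')\,\omega',\qquad \omega':=(\omega^*_j-j\omega^*_0)_{j\in S}.
$$
By \eqref{dioph}, $\omega'$ is Diophantine. Let $T_\xi$ be the average of $1/\tilde c$ over $\T^S$. The equation $\omega'\cdot\partial f=1/\tilde c-T_\xi$ has a real analytic solution $f$, which is $O(|\e|\delta_0^{-1/4})$ on a smaller strip. Put
$$
\omega_\xi:=\omega'/T_\xi,\qquad \varphi:=\varphi'+f(\varphi')\,\omega_\xi .
$$
The map $\varphi'\mapsto\varphi$ is an analytic diffeomorphism close to the identity, and $\dot\varphi=\omega_\xi$. Let $U_\xi$ be the function $\tilde U$ expressed in the variable $\varphi$. This proves (i) and (ii), with $\gamma=\min(\kappa/2,1/4)$.

Since $c-1$ is $\e$ times a regular map and $\Gamma$ is Lipschitz in $\xi$, the function $T_\xi-1$ has supremum and Lipschitz constant $O(\e)$. With the bound on $\omega^*-\omega^0$, this gives (iii). \hfill$\square$

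\medskip
\noindent{\em Proof of Corollary \ref{cor}.}
(i) By the continuity of $\Phi^{-1}$, there are $N$, $\varphi$ and a closed ball $\Xi\subset\R^N_{>0}$ on which $\omega_N\ne0$, such that $\|U^0_\xi(\varphi,\cdot)-u_0\|_s<\eta/2$ for all $\xi\in\Xi$. Here $S=\{1,\dots,N\}$. For small $\e$ the set $\Xi_\e$ is nonempty, and Theorem \ref{main}(ii) gives the claim.

(ii) The substitution $u(t,x)=\e v(\e^2t,\e x)$ leads to \eqref{pde} for $v$, with $F=\partial_xG(\e,v,|D|v)$ and
$$
G(\e,v,p):=\e^{-3}\big(f(\e v,\e^2p)-\e^2p+\e^2v^2\big).
$$
The function $G$ is real analytic near $\{0\}\times\R^2$. The perturbation $F$ is reversible, and $a_0=0$, $a_1=G_p$, $b_1=\partial_xa_1$. So (R) holds and Theorem \ref{main} applies. \hfill$\square$

\appendix

\section{The Birkhoff map}\label{birkhoff}

We use the following results on the map $\Phi(u)=(\zeta_n(u))_{n\ge1}$. Let $h^s_+$ be the space of complex sequences with $\sum_{n\ge1}n^{2s}|\zeta_n|^2<\infty$.
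\begin{enumerate}
\item For every $s\ge0$, $\Phi:H^s_{r,0}\to h_+^{s+1/2}$ is a real analytic diffeomorphism \cite{GK,GKT1,GKT3}.
\item The map $\Phi$ transforms the Benjamin-Ono equation into \eqref{freq}. The energy $\av{\frac12u|D|u-\frac13u^3}$ is a function of the actions, with partial derivatives $\omega_n(I)$ \cite{GK}.
\item The map $\Phi$ is canonical for the form $\av{\partial_x^{-1}\hat u\ \check u}$. On the manifold where exactly the $\zeta_j$ with $j\in S$ are nonzero, this form equals $\sum_{j\in S}d\varphi_j\wedge dI_j$, where $\varphi_j=\arg\zeta_j$ \cite{GK}.
\item One has $\zeta_n(u(\cdot+a))=e^{ina}\zeta_n(u)$ and $\zeta_n(u^\vee)=\overline{\zeta_n(u)}$.
\end{enumerate}
The last item follows from the definition in \cite{GK}, $\zeta_n=\langle1|f_n\rangle/\sqrt{\kappa_n}$. Here $\kappa_n>0$ depends only on the spectrum of the Lax operator. The $f_n$ are its unit eigenfunctions, normalized by $\langle1|f_0\rangle>0$ and $\langle f_n|e^{ix}f_{n-1}\rangle>0$. Translation of $u$ replaces $f_n$ by $e^{-ina}f_n(\cdot+a)$, and reflection replaces it by $\overline{f_n^\vee}$.

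\section{The Hilbert transform in new variables}\label{hilbert}

\begin{lemma}\label{kernel}
(i) For $e\in H^4$, the commutator $[\cH,e]$ is bounded from $L^2$ to $H^2$ and from $H^{-2}$ to $L^2$, with norms at most $C\|e\|_4$.\\
(ii) Let $g\in H^{k-2}$ be small with mean zero, and let $\chi=y+\beta+\partial_y^{-1}g$. There is an operator $G_\chi\in\mathcal B(L^2,H^2)$, holomorphic in $g$ and independent of $\beta$, such that $\cH_\chi:=\cH+G_\chi$ satisfies
$$
(\cH f)\circ\chi=\cH_\chi(f\circ\chi)
$$
for real $\chi$. For $0\le j\le k-2$, the map $g\mapsto\cH_\chi\in\mathcal B(H^j)$ is holomorphic.
\end{lemma}

\begin{proof}
The kernel of $\cH$ is $\frac1{2\pi}\cot\frac{y-y'}2$. If $e\in C^{r+1}(\T)$, then $(e(y)-e(y'))\cot\frac{y-y'}2$ belongs to $C^r(\T^2)$, with norm at most $C\|e\|_{C^{r+1}}$. Since $H^4\subset C^3$, this gives the first claim of (i). The second follows by duality.

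For real $\chi$, a change of variable shows that $G_\chi$ has the kernel
$$
-\frac1\pi\,\partial_{y'}\log\frac{\sin\frac12(\chi(y)-\chi(y'))}{\sin\frac12(y-y')} .
$$
Put $\eta:=\frac12\big(\partial^{-1}g(y)-\partial^{-1}g(y')\big)$. The quotient in this formula equals
$$
\cos\eta+\frac{\sin\eta}{\eta}\cdot\eta\cot\frac{y-y'}2 .
$$
This is a holomorphic function of $g$ with values in $C^3(\T^2)$, and it equals $1$ at $g=0$. So the kernel is holomorphic in small complex $g$, with values in $C^2(\T^2)$.

Finally, since $\cH$ commutes with $\partial_x$,
$$
\partial_y\cH_\chi f=\chi'\,\cH_\chi(\partial_yf/\chi'),\qquad f\in H^1 .
$$
This holds for real $g$, and by analyticity for complex $g$. Multiplication by $(\chi')^{\pm1}$ is bounded on $H^j$ for $0\le j\le k-2$. The last claim follows by induction on $j$.
\end{proof}

\end{document}
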